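\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Conjugacy growth in lattices of nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the polynomial degree of conjugacy growth is not a quasi-isometry invariant of finitely presented groups. Our examples are torsion-free nilpotent groups of class two which are lattices in the same Lie group and have the same finite quotients. They come from a construction that turns a system of rational quadratic forms into a group whose conjugacy growth records the largest dimension of a totally isotropic rational subspace. It follows that computing the conjugacy growth of nilpotent groups is at least as hard as Hilbert's tenth problem over $\Q$. We also show that conjugacy growth is a commensurability invariant of virtually nilpotent groups.
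\end{abstract}

\maketitle

\section{Introduction}

A simple way to measure a finitely generated group $G$ is to count the elements of length at most $n$. If $G$ is the fundamental group of a closed Riemannian manifold, this amounts to counting based loops. For closed geodesics one has to forget the base point, and this leads to the \emph{conjugacy growth function} $\xi_G(n)$, the number of conjugacy classes of $G$ containing an element of length at most $n$.

As usual, we write $f\preccurlyeq g$ if there is $C\in\N$ such that $f(n)\le Cg(Cn)$ for all $n\in \N$, and $f\sim g$ if $f\preccurlyeq g\preccurlyeq f$. Up to this equivalence, $\xi_G$ does not depend on the finite generating set. For instance, I.~Babenko \cite{Babenko} proved that the integral Heisenberg group has conjugacy growth $n^2\log n$, while its ordinary growth is $n^4$. A systematic study of these functions was begun by V.~Guba and M.~Sapir \cite{Guba-Sapir}.

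Ordinary growth is a quasi-isometry invariant. For conjugacy growth this is false: M.~Hull and D.~Osin \cite{Hull-Osin} found a finitely generated group of exponential conjugacy growth with a finite index subgroup that has only two conjugacy classes. Their group is a limit of an infinite sequence of small cancellation quotients, and so their method leaves open the question for finitely presented groups.

The natural place to look at this question is the class of virtually nilpotent groups. Indeed, a finitely generated solvable \cite{Br-Cor} or linear \cite{BCLM} group outside this class has exponential conjugacy growth, and all exponential functions are equivalent. Within the class there is some evidence for invariance. By the formula of H.~Bass \cite{Bass} and Y.~Guivarc'h \cite{Guiv}, ordinary growth can be read off from the ranks of the lower central factors. A.~Evetts \cite{Evetts} calculated the conjugacy growth of nilpotent groups of class two with infinite cyclic derived subgroup, and proved that for these groups it is preserved under commensurability. Our main theorem shows that, nevertheless, not even the exponent of conjugacy growth is a geometric invariant.

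\begin{thm}\label{thm:main}
For all $k,\ell\in\N$ there exist finitely presented torsion-free nilpotent groups $\Gamma_0,\dots,\Gamma_k$ of class two, and integers $d_1,\dots,d_k$, such that
$$\xi_{\Gamma_{i-1}}\preccurlyeq n^{d_i}\quad\mbox{and}\quad n^{d_i+\ell}\preccurlyeq \xi_{\Gamma_i}\qquad (i=1,\dots,k).$$
Moreover,
\begin{itemize}
\item all of these groups are cocompact lattices in the same simply connected nilpotent Lie group, and so are quasi-isometric;
\item all of them have isomorphic profinite completions.
\end{itemize}
\end{thm}

The second item may be compared with N.~Blackburn's theorem \cite{Blackburn} that finitely generated nilpotent groups are conjugacy separable. The finite quotients of such a group distinguish all of its conjugacy classes, and they determine its ordinary growth. Yet they do not determine how fast the conjugacy classes grow.

The study begun in \cite{Evetts} was continued by Evetts and M.~Lathouwers \cite{Ev-La}. We claim no priority for discrepancies between quasi-isometric groups that concern only logarithmic factors, such as the one in Babenko's formula. To our knowledge, Theorem \ref{thm:main} gives the first finitely presented examples in which the polynomial degree changes.

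The source of the examples is arithmetic. By a \emph{system} we mean a symmetric bilinear map $q:L\times L\to M$, where $L\ne 0$ and $M$ are free abelian groups of finite rank and the values of $q$ generate $M$. A subspace $W\le L\otimes\Q$ is \emph{totally isotropic} if $q(W,W)=0$. Let $w(q)$ be the largest dimension of such a subspace. Thus $w(q)\ge1$ if and only if the quadrics given by the coordinates of $q$ have a common rational point in projective space. To each system $q$ and each $m\in\N$ we attach a torsion-free nilpotent group $\Gamma(q,m)$ of class two.

\begin{thm}\label{thm:witt}
Let $q:L\times L\to M$ be a system, let $r$ and $s$ be the ranks of $L$ and $M$, and let $m\ge r$. Set $D:=2m^2+2sm(2m-1)$. Then
$$n^{D+2m\,w(q)}\ \preccurlyeq\ \xi_{\Gamma(q,m)}\ \preccurlyeq\ n^{D+2m\,w(q)+3r^2}.$$
\end{thm}

The error term $3r^2$ does not depend on $m$. Hence, for large $m$, the conjugacy growth of $\Gamma(q,m)$ determines $w(q)$. On the other hand, the quasi-isometry type of this group depends only on $q\otimes\R$, and its profinite completion depends only on the maps $q\otimes\Z_p$. So Theorem \ref{thm:main} follows from a failure of the Hasse principle. Another consequence is that a computable analogue of the Bass--Guivarc'h formula would have to decide the existence of rational points.

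\begin{cor}\label{cor:H10}
Suppose that there is an algorithm which, given a finite presentation of a torsion-free nilpotent group $G$ of class two and $d\in\N$, decides whether $\xi_G\preccurlyeq n^d$. Then there is an algorithm deciding whether a polynomial over $\Q$, in any number of variables, has a rational zero.
\end{cor}

Unlike the examples of Hull and Osin, the groups in Theorem \ref{thm:main} are not commensurable. This is unavoidable, by the following extension of the invariance result of \cite{Evetts}.

\begin{thm}\label{thm:comm}
If $H$ is a finite index subgroup of a finitely generated virtually nilpotent group $G$, then $\xi_H\sim\xi_G$.
\end{thm}

We prove Theorem \ref{thm:comm} in Section \ref{sec:comm}, and define the groups $\Gamma(q,m)$ in Section \ref{sec:constr}. The lower and upper bounds of Theorem \ref{thm:witt} are established in Sections \ref{sec:lower} and \ref{sec:upper} respectively. In Section \ref{sec:ex} we produce the examples for Theorem \ref{thm:main} and deduce Corollary \ref{cor:H10}.

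Encoding algebraic varieties in the commutator map of a group of class two is a well-established technique. It was used by F.~Grunewald and R.~Scharlau \cite{Gr-Sch} to study nilpotent groups with the same finite quotients, and by M.~du Sautoy \cite{duS} to make the points of an elliptic curve over finite fields appear in subgroup growth. The bound on the number of conjugacy classes in terms of commuting pairs, used in Lemma \ref{lem:cosets}, is a version of the familiar count for finite groups.

\section{Preliminaries}\label{sec:prelim}

Every free abelian group of finite rank that we meet is equipped with a fixed basis, and $|\cdot|$ denotes the corresponding supremum norm. We write $f\ll g$, or $f=O(g)$, if $f\le Cg$ for a constant $C$. From Section \ref{sec:constr} onwards this constant may depend on $q$, on $m$ and on choices made once and for all, but never on $n$ or on the objects being counted.

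A subspace of $\Q^a$ of dimension $i$ projects injectively onto some $i$ of the coordinates. Hence it contains at most $(2n+1)^i$ integer points of norm at most $n$. We will use this repeatedly.

A subgroup $\Lambda\le\Z^a$ is \emph{primitive} if $\Z^a/\Lambda$ is torsion-free. We denote by $\det\Lambda\ge 1$ the Euclidean covolume of $\Lambda$ in its real span, and by $\Lambda^\perp$ the group of integer vectors orthogonal to $\Lambda$. If $\Lambda$ has rank $i$, its \emph{successive minima} are the numbers $1\le \lambda_1\le\dots\le\lambda_i$, where $\lambda_j$ is the least $\lambda$ such that $\Lambda$ contains $j$ independent vectors of norm at most $\lambda$. The first three statements below are standard in the geometry of numbers (see \cite{Cassels,Schmidt}), the second being a form of Minkowski's second theorem. The fourth is due to W.~Schmidt \cite{Schmidt}.

\begin{lemma}\label{lem:lattices}
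Let $\Lambda\le\Z^a$ be a primitive subgroup of rank $i$. The following hold, with constants depending only on $a$.
\begin{itemize}
\item[(i)] $\det\Lambda^\perp=\det\Lambda$.
\item[(ii)] $\det\Lambda\ll\lambda_1\cdots\lambda_i\ll\det\Lambda$.
\item[(iii)] If $\lambda_i\le n$, then $\Lambda$ has $O(n^i/\det\Lambda)$ points of norm at most $n$.
\item[(iv)] For $T\ge 1$, there are $O(T^a)$ primitive subgroups of $\Z^a$ of rank $i$ and covolume at most $T$.
\end{itemize}
\end{lemma}

We will also use some basic facts about a finitely generated torsion-free nilpotent group $K$. All of its subgroups are finitely generated, it is finitely presented, and the quotient of $K$ by its centre is torsion-free. The \emph{Hirsch length} $h(K)$ is the sum of the ranks of the upper central factors.

\section{Conjugacy growth of finite index subgroups}\label{sec:comm}

Let $\alpha$ be an automorphism of a group $K$ with $\alpha^k=1$. Recall that $H^1(\Z/k\Z,K)$ is the set of elements $u\in K$ with $u\,\alpha(u)\cdots\alpha^{k-1}(u)=1$, where $u$ is identified with $c^{-1}u\,\alpha(c)$ for all $c\in K$.

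\begin{lemma}\label{lem:H1}
If $K$ is finitely generated, torsion-free and nilpotent, then $|H^1(\Z/k\Z,K)|\le k^{h(K)}$.
\end{lemma}

\begin{proof}
We use induction on the nilpotency class. Let $Z$ be the centre of $K$. The abelian group $H^1(\Z/k\Z,Z)$ is a quotient of a subgroup of $Z$ and is annihilated by $k$, so its order is at most $k^{h(Z)}$. By \cite[I.5.7, Prop.~42]{Serre}, the non-empty fibres of the map
$$H^1(\Z/k\Z,K)\to H^1(\Z/k\Z,K/Z)$$
are orbits of this abelian group. The claim follows because $h(K)=h(Z)+h(K/Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
There is a torsion-free nilpotent subgroup $N\le H$ which is normal and of finite index in $G$. It suffices to show that $\xi_N\sim\xi_G$, since the same argument then applies to $N\le H$. Let $k:=|G:N|$. The word metrics of $G$ and $N$ are bi-Lipschitz equivalent on $N$, and each conjugacy class of $G$ contains at most $k$ conjugacy classes of $N$. Hence $\xi_N\preccurlyeq\xi_G$.

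For the converse, fix $x\in N$. We claim that the solutions of $g^k=x$ lie in at most $k^{h(N)+1}$ conjugacy classes of $G$. These solutions belong to $C_G(x)$, which is a union of at most $k$ cosets of $K:=C_N(x)$. Consider a coset $Kg$ with $g^k=x$, and define $\alpha(u):=gug^{-1}$ for $u\in K$. Then $\alpha^k=1$, and for all $u,c\in K$ we have
$$(ug)^k=u\,\alpha(u)\cdots\alpha^{k-1}(u)\,x,\qquad c^{-1}(ug)c=c^{-1}u\,\alpha(c)\,g.$$
Thus the $K$-conjugacy classes of solutions in $Kg$ correspond to the elements of $H^1(\Z/k\Z,K)$, and the claim follows from Lemma \ref{lem:H1}.

If $g\in G$ has length at most $n$, then $g^k$ belongs to $N$ and has length at most $Cn$ there, for some constant $C$. Therefore $\xi_G(n)\le k^{h(N)+1}\xi_N(Cn)$.
\end{proof}

\section{Constructing nilpotent groups from quadratic forms}\label{sec:constr}

{\bf Main construction.} Let $q:L\times L\to M$ be a system, where $L=\Z^r$ and $M=\Z^s$. Fix $m\ge r$ and set $a:=2m$. An element $x=(x_1,\dots,x_a)\in L^a$ will be regarded as an $r\times a$ matrix with columns $x_i$. So, for a matrix $y\in\Z^{a\times m}$, the product $xy$ belongs to $L^m$. Define
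$$V:=L^a\oplus\Z^{a\times m},\qquad A:=M^{\binom a2}\oplus L^m .$$
These are free abelian groups of ranks
$$d:=ra+am,\qquad c:=sm(2m-1)+rm,$$
and the number $D$ from Theorem \ref{thm:witt} satisfies
\begin{equation}\label{eq:D}
D=2c+am-ra.
\end{equation}
For $v=(x,y)$ and $v'=(x',y')$ in $V$, put
$$\beta(v,v'):=\Bigl(\bigl(q(x_i,x'_j)\bigr)_{i<j},\ xy'\Bigr)\in A.$$
Since $\beta$ is bilinear, the rule
\begin{equation}\label{eq:law}
(v,z)(v',z'):=(v+v',\,z+z'+\beta(v,v'))
\end{equation}
makes $V\times A$ into a group, which we call $\Gamma=\Gamma(q,m)$. It is a central extension of $A$ by $V$, and so it is finitely generated, torsion-free and nilpotent. The commutator of $(v,z)$ and $(v',z')$ is $(0,\langle v,v'\rangle)$, where
\begin{equation}\label{eq:bracket}
\begin{split}
\langle v,v'\rangle&:=\beta(v,v')-\beta(v',v)\\
&\phantom{:}=\Bigl(\bigl(q(x_i,x'_j)-q(x_j,x'_i)\bigr)_{i<j},\ xy'-x'y\Bigr).
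\end{split}
\end{equation}
Taking for $v$ and $v'$ matrices with a single non-zero entry, one sees that these brackets generate $A$. Hence $A$ is the derived subgroup, and $\Gamma$ has class two.

For a commutative ring $R$, we say that two systems are \emph{isomorphic over} $R$ if there are isomorphisms of modules $L\otimes R\to L'\otimes R$ and $M\otimes R\to M'\otimes R$ carrying one bilinear map to the other.

\begin{lemma}\label{lem:forms}
Let $q$ and $q'$ be systems.
\begin{itemize}
\item[(i)] If they are isomorphic over $\R$, then $\Gamma(q,m)$ and $\Gamma(q',m)$ are cocompact lattices in the same simply connected nilpotent Lie group.
\item[(ii)] If they are isomorphic over $\Z_p$ for every prime $p$, then $\Gamma(q,m)$ and $\Gamma(q',m)$ have isomorphic profinite completions.
\end{itemize}
\end{lemma}

\begin{proof}
Formula \eqref{eq:law} defines a group $\Gamma_R$ on $(V\otimes R)\times(A\otimes R)$, which depends only on $m$ and on the isomorphism class of $q$ over $R$. Evidently $\Gamma$ is a cocompact lattice in $\Gamma_\R$, proving (i).

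For (ii), it is enough to check that $\widehat\Gamma=\prod_p\Gamma_{\Z_p}$, that is, that the kernels $kV\times kA$ of the maps $\Gamma\to\Gamma_{\Z/k\Z}$ are cofinal among the finite index subgroups. A normal subgroup of index $k$ contains $kA$, and it contains the elements
$$(v,0)^{2k}=\bigl(2kv,\,k(2k-1)\beta(v,v)\bigr),\qquad v\in V.$$
Hence it contains $2kV\times 2kA$.
\end{proof}

We now turn conjugacy growth into a question about lattice points. For $v\in V$ let $I_v:=\{\langle v,v'\rangle\,|\,v'\in V\}\le A$. The conjugacy class of $(v,z)$ in $\Gamma$ is $\{v\}\times(z+I_v)$. Denote by $\nu(v,n)$ the number of cosets of $I_v$ in $A$ that contain an element of norm at most $n^2$.

\begin{lemma}\label{lem:box}
We have $\xi_\Gamma(n)\sim\sum_{|v|\le n}\nu(v,n)$.
\end{lemma}

\begin{proof}
The sum counts the conjugacy classes meeting the box $\{(v,z)\,|\,|v|\le n,\ |z|\le n^2\}$, so we only need to compare boxes with balls. By \eqref{eq:law}, an element $(v,z)$ of length at most $n$ satisfies $|v|\ll n$ and $|z|\ll n^2$.

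Conversely, let $e,e'$ be basis vectors of $V$. An integer $t$ with $|t|\ll n^2$ can be written as $t_1n+t_2$ with $|t_1|,|t_2|\ll n$. Then
$$t\langle e,e'\rangle=\langle t_1e,ne'\rangle+\langle t_2e,e'\rangle$$
has length $O(n)$ in $\Gamma$. As the brackets generate $A$, every element of $A$ of norm $O(n^2)$ has length $O(n)$. Finally, each element of the box is a product of a word of length $O(n)$ in the elements $(e,0)$ and an element of $A$ of norm $O(n^2)$.
\end{proof}

\begin{lemma}\label{lem:cosets}
For $v\in V$ and $n\in\N$ the following hold.
\begin{itemize}
\item[(i)] $\nu(v,n)\ge n^{2c}\big/\#\{z\in I_v\,|\,|z|\le 2n^2\}$.
\item[(ii)] If $|v|\le n$, then $\nu(v,n)\ll n^{2c-d}\,\kappa(v,n)$, where
$$\kappa(v,n):=\#\{v'\in V\,|\,|v'|\le 2n,\ \langle v,v'\rangle=0\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
There are at least $n^{2c}$ elements of norm at most $n^2$ in $A$, and any two of them in the same coset differ by an element of $I_v$ of norm at most $2n^2$. This gives (i).

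For (ii), let $v'$ range over the vectors of norm at most $n$, of which there are at least $n^d$. The bracket $\langle v,v'\rangle$ has norm $O(n^2)$ and takes each value at most $\kappa(v,n)$ times. Hence each coset counted by $\nu(v,n)$ contains at least $n^d/\kappa(v,n)$ elements of norm $O(n^2)$. There are only $O(n^{2c})$ such elements in $A$.
\end{proof}

\section{Conjugacy classes from isotropic subspaces}\label{sec:lower}

We keep the notation of Section \ref{sec:constr}, and write $w:=w(q)$. The idea behind the next statement is that if the columns of $x$ lie in a totally isotropic subspace, then two sources of commutators overlap, and this keeps $I_{(x,y)}$ small.

\begin{prop}\label{prop:lower}
We have $n^{D+aw}\preccurlyeq\xi_\Gamma$.
\end{prop}

\begin{proof}
Choose a subgroup $W\le L$ with basis $p_1,\dots,p_w$ such that $q(W,W)=0$, and let
$$P:=\{p\in L\,|\,q(W,p)=0\}.$$
Then $W\le P$. Since $L/P$ is torsion-free, we can write $L=P\oplus P'$. Let $t$ be the rank of $P$. A subscript $\R$ will denote the tensor product with $\R$.

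For $x\in W_\R^a$ and $y\in\R^{a\times m}$, consider the linear map on $(P'_\R)^a$ given by
$$\Phi_{x,y}(u):=\Bigl(\bigl(q(x_i,u_j)-q(x_j,u_i)\bigr)_{i<j},\ uy\Bigr).$$
It depends linearly on $(x,y)$. We first observe that it is injective when $x=(p_1,\dots,p_w,0,\dots,0)$ and $y$ consists of the $m\times m$ identity matrix followed by $m$ zero rows. Indeed, suppose that $\Phi_{x,y}(u)=0$. The equation $uy=0$ says that $u_1=\dots=u_m=0$. If $j>m$, then $x_j=0$ because $m\ge r\ge w$, and so $q(p_i,u_j)=0$ for all $i\le w$. Thus $u_j\in P_\R\cap P'_\R=0$.

Consequently this point $(x,y)$ has a compact neighbourhood $U$ in $W_\R^a\times\R^{a\times m}$ on which the maps $\Phi_{x,y}$ are uniformly bounded below. By linearity,
\begin{equation}\label{eq:inj}
n|u|\ll|\Phi_{x,y}(u)|\quad\mbox{for all }(x,y)\in nU\mbox{ and }u\in(P'_\R)^a.
\end{equation}

Now take $v=(x,y)\in(W^a\times\Z^{a\times m})\cap nU$. Given $v'=(x',y')\in V$, write $x'=u^0+u$ with $u^0\in P^a$ and $u\in(P')^a$. As $q(W,P)=0$, formula \eqref{eq:bracket} becomes
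$$\langle v,v'\rangle=\Bigl(\bigl(q(x_i,u_j)-q(x_j,u_i)\bigr)_{i<j},\ b-uy\Bigr),\qquad b:=xy'-u^0y.$$
Here $uy\in(P')^m$, and $b\in P^m$ because $W\le P$. Suppose that this bracket has norm at most $2n^2$. Then $|b|\ll n^2$ and $|\Phi_{x,y}(u)|\ll n^2$, so $|u|\ll n$ by \eqref{eq:inj}. For a fixed $v$, the bracket is determined by $b$ and $u$. Recalling that $a=2m$, we obtain
$$\#\{z\in I_v\,|\,|z|\le 2n^2\}\ll n^{2tm}\cdot n^{(r-t)a}=n^{ra}.$$
By Lemma \ref{lem:cosets}(i), $\nu(v,n)\gg n^{2c-ra}$.

For large $n$, the number of such vectors $v$ is $\gg n^{aw+am}$, and all of them have norm $O(n)$. Since $\nu(v,n)$ is non-decreasing in $n$, Lemma \ref{lem:box} and \eqref{eq:D} show that
$$n^{D+aw}=n^{aw+am}\cdot n^{2c-ra}\preccurlyeq\xi_\Gamma. \qedhere$$
\end{proof}

\section{Counting commuting pairs}\label{sec:upper}

Let $\pi(n)$ denote the number of pairs $(v,v')\in V\times V$ with $|v|,|v'|\le n$ and $\langle v,v'\rangle=0$. By Lemmas \ref{lem:box} and \ref{lem:cosets}(ii),
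\begin{equation}\label{eq:pairs}
\xi_\Gamma(n)\preccurlyeq n^{2c-d}\,\pi(2n).
\end{equation}
The upper bound in Theorem \ref{thm:witt} will therefore follow from

\begin{prop}\label{prop:pairs}
We have $\pi(n)\ll n^{2am+aw+3r^2}$.
\end{prop}

The proof needs two lemmas, one for each component of \eqref{eq:bracket}. The first is the only place where the upper bound uses the arithmetic of $q$. In it we view elements of $L^a$ as linear maps $\Q^a\to L\otimes\Q$.

\begin{lemma}\label{lem:pencil}
Suppose that $x,x'\in L^a$ satisfy $q(x_i,x'_j)=q(x_j,x'_i)$ for all $i,j$. Then there is $\lambda\in\{0,1,\dots,r\}$ such that
$$\dim x'\bigl(\ker(x+\lambda x')\bigr)\le w.$$
\end{lemma}

\begin{proof}
By bilinearity, $q(x\eta,x'\theta)=q(x\theta,x'\eta)$ for all $\eta,\theta\in\Q^a$. Set $P_\lambda:=x'(\ker(x+\lambda x'))\le L\otimes\Q$. If $\eta\in\ker(x+\lambda x')$ and $\theta\in\ker(x+\mu x')$, the last equation reads
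$$-\lambda\, q(x'\eta,x'\theta)=-\mu\, q(x'\eta,x'\theta).$$
Hence $q(P_\lambda,P_\mu)=0$ whenever $\lambda\ne\mu$.

Since $L\otimes\Q$ has dimension $r$, one of the $r+1$ subspaces $P_0,\dots,P_r$ is contained in the sum of the preceding ones (the empty sum being zero). This subspace is orthogonal to itself, and so its dimension is at most $w$.
\end{proof}

\begin{lemma}\label{lem:product}
The number of pairs $(x,y)\in\Z^{r\times a}\times\Z^{a\times m}$ with $|x|,|y|\le n$ and $xy=0$ is $O(n^{am+r^2})$.
\end{lemma}

\begin{proof}
Consider such a pair, and let $j\le r$ be the rank of $x$. The group $K:=\{\eta\in\Z^a\,|\,x\eta=0\}$ is primitive of rank $a-j$. Its orthogonal complement has rank $j$ and contains the rows of $x$, so $\det K\ll n^j$ by parts (i) and (ii) of Lemma \ref{lem:lattices}.

Let $\Lambda$ be the set of integer points in the rational span of $\{\eta\in K\,|\,|\eta|\le n\}$, and let $i\le a-j$ be its rank. Then $\Lambda$ is primitive, and its successive minima are the first $i$ successive minima of $K$. All minima are at least $1$, so Lemma \ref{lem:lattices}(ii) gives
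$$\det\Lambda\ll\det K\ll n^j.$$

Let us count the pairs that give rise to the same $i$, $j$ and $\Lambda$. The $m$ columns of $y$ lie in $\Lambda$, and by Lemma \ref{lem:lattices}(iii) there are $O(n^i/\det\Lambda)$ choices for each of them. The $r$ rows of $x$ lie in $\Lambda^\perp$, leaving $O(n^{a-i})$ choices for each. Thus the number of these pairs is
$$\ll n^{im+r(a-i)}(\det\Lambda)^{-m}.$$
Splitting the values of $\det\Lambda$ into dyadic ranges and using Lemma \ref{lem:lattices}(iv), we get
$$\sum_{\det\Lambda\ll n^j}(\det\Lambda)^{-m}\ll n^{j(a-m)}=n^{jm}.$$
So the pairs with given $i$ and $j$ number $O(n^e)$, where $e:=im+r(a-i)+jm$. Write $i=a-j-g$ with $g\ge0$. Then
$$e=am+rj-g(m-r)\le am+r^2,$$
because $j\le r\le m$. There are only boundedly many possibilities for $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Call a pair $v=(x,y)$, $v'=(x',y')$ \emph{reduced} if $\langle v,v'\rangle=0$ and $\dim x'(\ker x)\le w$. For each $\lambda$, the substitution $(v,v')\mapsto(v+\lambda v',v')$ is injective and preserves the bracket. By Lemma \ref{lem:pencil}, every pair counted by $\pi(n)$ becomes reduced after such a substitution with $0\le\lambda\le r$, and its norm is then at most $(r+1)n$. Hence it suffices to prove the stated bound for the number of reduced pairs with $|v|,|v'|\le n$.

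Fix $x$. The matrix formed by the rows of $x$ and $x'$ together has rank
$$\operatorname{rank}x+\dim x'(\ker x)\le\operatorname{rank}x+w.$$
Therefore one can select $w$ rows of $x'$ which, together with the rows of $x$, span all of the other rows of $x'$ over $\Q$. There are $O(n^{aw})$ choices for the selected rows and their positions. Each of the remaining rows then lies in a known subspace of dimension at most $2r$. In total this leaves $O(n^{aw+2r^2})$ possibilities for $x'$.

There are $O(n^{am})$ possibilities for $y$. Once $x$, $x'$ and $y$ are given, the matrix $y'$ has to satisfy $xy'=x'y$. Any two solutions differ by an element of
$$S(x):=\{y''\in\Z^{a\times m}\,|\,|y''|\le 2n,\ xy''=0\}.$$
Summing over $x$ and applying Lemma \ref{lem:product}, we see that the number of reduced pairs is
$$\ll n^{aw+2r^2}\cdot n^{am}\sum_{|x|\le n}\#S(x)\ll n^{2am+aw+3r^2}. \qedhere$$
\end{proof}

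\begin{proof}[Proof of Theorem \ref{thm:witt}]
The lower bound is Proposition \ref{prop:lower}, as $a=2m$. By \eqref{eq:D} we have $2c-d+2am=D$. So the upper bound follows from \eqref{eq:pairs} and Proposition \ref{prop:pairs}.
\end{proof}

\section{Quasi-isometric examples}\label{sec:ex}

To apply Theorem \ref{thm:witt} we need systems which are isomorphic over larger rings but have different values of $w$. Over the reals a single binary form is enough.

\begin{ex}\label{ex:binary}
For $\delta=1,2$ let $L=\Z^2$, $M=\Z$ and
$$q_\delta\bigl((p_1,p_2),(p_1',p_2')\bigr):=p_1p_1'-\delta p_2p_2'.$$
These systems are isomorphic over $\R$. We have $w(q_1)=1$, while $w(q_2)=0$ because $\sqrt2$ is irrational. Take $m=7$, so that $D=280$. The groups $\Gamma(q_1,7)$ and $\Gamma(q_2,7)$ are lattices in the same Lie group of dimension $231$, and
$$\xi_{\Gamma(q_2,7)}\preccurlyeq n^{292},\qquad n^{294}\preccurlyeq\xi_{\Gamma(q_1,7)}.$$
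\end{ex}

In order to control the finite quotients as well, we use a classical counterexample to the Hasse principle.

\begin{ex}\label{ex:hasse}
Consider the six-dimensional $\Q$-algebras
\begin{align*}
E_0&:=\Q(\sqrt{13})\times\Q(\sqrt{17})\times\Q(\sqrt{221}),\\
E_1&:=\Q\times\Q\times\Q(\sqrt{13},\sqrt{17}).
\end{align*}
In every completion $F$ of $\Q$, at least one of $13$, $17$ and $221=13\cdot17$ is a square. Indeed, $17$ is a square in $\R$, $\Q_2$ and $\Q_{13}$, the number $13$ is a square in $\Q_{17}$, and for the other primes one uses the multiplicativity of the Legendre symbol. The two remaining numbers define the same quadratic algebra $F'$ over $F$ (possibly $F\times F$), and so
$$E_0\otimes F\cong F\times F\times F'\times F'\cong E_1\otimes F.$$
It follows that the maximal orders $\cO_0\subset E_0$ and $\cO_1\subset E_1$ become isomorphic rings after tensoring with $\R$ or with any $\Z_p$.

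For $\cO=\cO_i$ put $L:=\operatorname{Hom}(\cO,\Z)$. Given $f,g\in L$, let $q^{(i)}(f,g)$ be the bilinear form on $\cO$ defined by
$$(u,u')\mapsto f(uu')g(1)+g(uu')f(1)-f(u)g(u')-g(u)f(u'),$$
and let $M$ be the group generated by these forms. This construction uses only the ring structure of $\cO$, and it commutes with tensoring by the flat $\Z$-algebras $\R$ and $\Z_p$. Hence the systems $q^{(0)}$ and $q^{(1)}$ are isomorphic over $\R$ and over every $\Z_p$.

The equation $q^{(i)}(f,f)=0$ means that $f(uu')f(1)=f(u)f(u')$ for all $u,u'\in \cO$. If $f\neq0$, this forces $f(1)\ne0$, and it says that $f/f(1)$ is a ring homomorphism to $\Q$. Such a homomorphism exists for $\cO_1$ but not for $\cO_0$. Thus $w(q^{(0)})=0$ and $w(q^{(1)})\ge1$.
\end{ex}

One more observation is required. The \emph{direct sum} $q\oplus q'$ of two systems is the system on $L\oplus L'$, with values in $M\oplus M'$, that applies $q$ and $q'$ to the two coordinates separately.

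\begin{lemma}\label{lem:sum}
We have $w(q\oplus q')=w(q)+w(q')$.
\end{lemma}

\begin{proof}
A subspace is totally isotropic for $q\oplus q'$ if and only if its two projections are totally isotropic for $q$ and $q'$ respectively. It remains to note that every subspace is contained in the direct sum of its projections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $0\le i\le k$, let $Q_i$ be the direct sum of $i$ copies of $q^{(1)}$ and $k-i$ copies of $q^{(0)}$. These systems are isomorphic over $\R$ and over every $\Z_p$. In particular, they have the same ranks $r=6k$ and $s$. By Lemma \ref{lem:sum}, $w(Q_i)\ge w(Q_{i-1})+1$ for $i\ge 1$.

Choose $m\ge r$ with $2m\ge 3r^2+\ell$, and set $\Gamma_i:=\Gamma(Q_i,m)$. By Lemma \ref{lem:forms}, these groups have isomorphic profinite completions and are cocompact lattices in the same Lie group. They are quasi-isometric by the \v Svarc--Milnor lemma. Finally, let
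$$d_i:=D+2m\,w(Q_{i-1})+3r^2.$$
Then $D+2m\,w(Q_i)\ge d_i+\ell$, and Theorem \ref{thm:witt} gives $\xi_{\Gamma_{i-1}}\preccurlyeq n^{d_i}$ and $n^{d_i+\ell}\preccurlyeq\xi_{\Gamma_i}$.
\end{proof}

\begin{rem}
Equip the Lie group of Theorem \ref{thm:main} with a left-invariant Riemannian metric. Its quotients by $\Gamma_0,\dots,\Gamma_k$ are closed nilmanifolds with isometric universal covers. For each of them, the number of free homotopy classes of loops of length at most $n$ is equivalent to the conjugacy growth of the fundamental group. So these counts differ by arbitrarily large powers of $n$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:H10}]
B.~Poonen \cite{Poonen} proved that if one can decide whether a smooth projective geometrically integral variety over $\Q$ has a rational point, then one can decide this for every variety over $\Q$. So it suffices to decide whether finitely many given homogeneous polynomials over $\Z$ have a common non-zero rational solution.

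After multiplying each polynomial by suitable powers of each of the variables in turn, we may assume that they all have the same degree $e$. They then become linear forms in the coordinates of the Veronese embedding of degree $e$. The image of this embedding is cut out by explicit quadrics, and the embedding is a bijection on rational points onto its image. Adding the squares of the linear forms to these quadrics, we obtain a quadratic map $f:\Z^r\to\Z^{s'}$ which has a non-trivial zero if and only if the original polynomials do.

Let $q(p,p'):=f(p+p')-f(p)-f(p')$, with values in the subgroup that they generate. Then $f$ has a non-trivial zero if and only if $w(q)\ge1$. Take $m:=2r^2$. A finite presentation of $\Gamma(q,m)$ can be written down from \eqref{eq:bracket}. Since $2m>3r^2$, Theorem \ref{thm:witt} shows that $\xi_{\Gamma(q,m)}\preccurlyeq n^{D+3r^2}$ if and only if $w(q)=0$.
\end{proof}

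We end by pointing out what has not been proved. Theorem \ref{thm:witt} locates the exponent of $\xi_{\Gamma(q,m)}$ only up to the additive error $3r^2$. Also, Theorem \ref{thm:comm} shows that our approach cannot produce \emph{commensurable} finitely presented groups with different conjugacy growth, and we do not settle that question here.

\begin{thebibliography}{99}

\bibitem{Babenko} I.~K. Babenko, \emph{Closed geodesics, asymptotic volume, and characteristics of group growth}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 675--711.

\bibitem{Bass} H. Bass, \emph{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. (3) 25 (1972), 603--614.

\bibitem{Blackburn} N. Blackburn, \emph{Conjugacy in nilpotent groups}, Proc. Amer. Math. Soc. 16 (1965), 143--148.

\bibitem{Br-Cor} E. Breuillard, Y. Cornulier, \emph{On conjugacy growth for solvable groups}, Illinois J. Math. 54 (2010), 389--395.

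\bibitem{BCLM} E. Breuillard, Y. Cornulier, A. Lubotzky, C. Meiri, \emph{On conjugacy growth of linear groups}, Math. Proc. Cambridge Philos. Soc. 154 (2013), 261--277.

\bibitem{Cassels} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{duS} M. du Sautoy, \emph{A nilpotent group and its elliptic curve: non-uniformity of local zeta functions of groups}, Israel J. Math. 126 (2001), 269--288.

\bibitem{Evetts} A. Evetts, \emph{Conjugacy growth in the higher Heisenberg groups}, Glasg. Math. J. 65 (2023), S148--S169.

\bibitem{Ev-La} A. Evetts, M. Lathouwers, \emph{Twisted conjugacy growth of virtually nilpotent groups}, preprint, 2025.

\bibitem{Gr-Sch} F. Grunewald, R. Scharlau, \emph{A note on finitely generated torsion-free nilpotent groups of class $2$}, J. Algebra 58 (1979), 162--175.

\bibitem{Guba-Sapir} V. Guba, M. Sapir, \emph{On the conjugacy growth functions of groups}, Illinois J. Math. 54 (2010), 301--313.

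\bibitem{Guiv} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{Hull-Osin} M. Hull, D. Osin, \emph{Conjugacy growth of finitely generated groups}, Adv. Math. 235 (2013), 361--389.

\bibitem{Poonen} B. Poonen, \emph{Existence of rational points on smooth projective varieties}, J. Eur. Math. Soc. 11 (2009), 529--543.

\bibitem{Schmidt} W.~M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
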